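\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{microtype,enumitem}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
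\newcommand{\HH}{\mathbb H}\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\ZZ}{\mathcal Z}\newcommand{\II}{\mathcal I}
\newcommand{\OO}{\mathcal O}\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}\newcommand{\TT}{\mathscr T}
\newcommand{\eps}{\varepsilon}
\newcommand{\arxiv}[1]{\href{https://arxiv.org/abs/#1}{arXiv:\nolinkurl{#1}}}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=3pt,topsep=5pt}
\allowdisplaybreaks[2]

\title[Abelian fundamental groups in almost positive curvature]{Almost positive sectional curvature with\\ prescribed finite abelian fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C30, 57S15}
\keywords{Almost positive sectional curvature, fundamental group, lens spaces, free torus actions, Cheeger deformation, Gaudin Hamiltonians}

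\begin{document}
\begin{abstract}
We prove that every finite abelian group is the fundamental group of a closed orientable manifold with nonnegative sectional curvature that is positively curved on an open dense set. The dimension depends only on the number of generators and can be taken odd or even. Thus, for almost positive curvature, Chern's question on abelian subgroups has a negative answer for every prime and every rank, and the analogue of Rong's almost cyclicity conjecture fails. The examples are products of lens spaces. They are quotients of one metric on $(S^{4n-1})^N$, $n\ge4N^3$, on which a torus of rank $N$ acts freely and isometrically. The inverse metric is built from Gaudin Hamiltonians, and its flat planes give commuting pairs of rational matrix functions. We show that no such pair exists at a generic point by letting the diagonal entries of a Gram matrix tend to infinity one at a time.
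\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}
Let $g$ be a metric of nonnegative sectional curvature on a closed manifold $M$, and let
\[
 \ZZ(g)=\{p\in M:\text{some two-plane in }T_pM\text{ has curvature zero}\}.
\]
This set is compact. The metric is called \emph{quasipositively curved} when $\ZZ(g)\ne M$ and \emph{almost positively curved} when $\ZZ(g)$ is nowhere dense. Either condition forces $\pi_1(M)$ to be finite, by the splitting theorem~\cite{CheegerGromoll}. We show that among abelian groups there is no further restriction.

\subsection{Background and the role of the fundamental group}
An abelian group acting freely and isometrically on a round sphere is cyclic. Chern asked in 1965 whether abelian subgroups of $\pi_1(M)$ are cyclic for every closed positively curved $M$. Shankar~\cite{Shankar} gave a counterexample with group $\Z_2^2$. Bazaikin~\cite{Bazaikin} and Grove and Shankar~\cite{GroveShankar} then realized $\Z_3^2$. Whether $\Z_p^2$ occurs for larger primes is open. Rong conjectured that the fundamental group of a closed positively curved $m$-manifold has a cyclic subgroup whose index is bounded in terms of $m$, and he proved such bounds under pinching and symmetry hypotheses~\cite{RongAnnals,RongInvent}. One reason to expect this is Berger's theorem on zeros of Killing fields~\cite{Berger}. It implies that no torus of rank two acts freely and isometrically in positive curvature.

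Wilking~\cite{Wilking} showed that almost positive curvature is a weaker condition on the underlying manifold. Some of his examples have fundamental group $\Z_2^2$ and violate the conclusion of Synge's theorem~\cite{Synge}. Further constructions are due to Tapp~\cite{Tapp}, Kerin~\cite{Kerin}, and DeVito and Nance~\cite{DeVitoNance}, who treated an irreducible symmetric space of rank two. Kerr and Tapp~\cite{KerrTapp} obtained quasipositively curved cyclic quotients of $T^1S^6$. Gao and Liu~\cite{GaoLiu} recently realized $\Z_3$ and $S_3$ with almost positive curvature in dimensions $12$ and $24$. All of these groups are consistent with Rong's conjecture.

Products of spheres are natural candidates for larger abelian groups. Positive curvature has now been constructed on several of them, including $S^2\times S^2$ by Brendle and Hung~\cite{BrendleHung}, $S^3\times S^3$ by Guo, Fang and Lu~\cite{GuoFangLu}, and $S^7\times S^7$ by Li and Petersen~\cite{LiPetersen}. These three results are preprints. By Synge's theorem, the last two metrics cannot descend to nontrivial products of lens spaces. Under the different hypothesis of positive second intermediate Ricci curvature, DeVito, Dom\'inguez-V\'azquez, Gonz\'alez-\'Alvaro and Rodr\'iguez-V\'azquez~\cite{DDGR} found quotients of $S^7\times S^7$ with group $\Z_2\times\Z_d$. Here we allow any number of factors and keep the Hopf action on each factor isometric.

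\subsection{Main results}
Write $L_q^{4n-1}=S^{4n-1}/\Z_q$, where $\Z_q$ acts on $\C^{2n}$ by scalars. The value $q=1$ is allowed.

\begin{maintheorem}\label{thm:groups}
Let $N\ge2$ and $n\ge4N^3$. For all positive integers $q_1,\ldots,q_N$, the manifold
\[
 L_{q_1}^{4n-1}\times\cdots\times L_{q_N}^{4n-1}
\]
admits a real-analytic metric of almost positive curvature. Hence every finite abelian group with at most $N$ generators is the fundamental group of a closed orientable almost positively curved manifold of dimension $N(4n-1)$.
\end{maintheorem}

For $N=3$ this gives all the groups $\Z_p^3$ in a single odd dimension. A cyclic subgroup of $\Z_p^3$ has index at least $p^2$, so Rong's conjecture does not extend to almost positive curvature. For even $N$, Synge's theorem shows that the examples with nontrivial fundamental group admit no positively curved metric.

All these metrics are quotients of one metric, which we describe by its values on covectors. View $V=\HH^n$ as a complex Hermitian space by right multiplication, and let $J$ be right multiplication by $\mathbf j$. Then $J$ is antiunitary, $J^2=-1$, and $\Sp(n)\subset\UU(V)$ is the fixed group of $\sigma(A)=JAJ^{-1}$. On $\mathfrak u(V)$ use $Q(A,B)=-\tfrac12\Real\tr(AB)$. Put
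\[
 M=(S^{4n-1})^N,\qquad \II=\{\pm1,\ldots,\pm N\}.
\]
The round metric identifies a covector $\xi$ at $(p_1,\ldots,p_N)$ with a tangent vector $(v_1,\ldots,v_N)$. Its momenta are
\begin{equation}\label{eq:momenta}
 x_j=v_jp_j^*-p_jv_j^*,\quad x_{-j}=\sigma(x_j)\quad(1\le j\le N),\qquad
 \mu=\sum_{j\in\II}x_j\in\mathfrak{sp}(n).
\end{equation}
Let $\mu_m\in\mathfrak{sp}(m)$ be the upper left $m\times m$ quaternionic block of $\mu$. Define
\begin{equation}\label{eq:metric}
 |\xi|_g^2=\sum_{j=1}^N|v_j|^2+\sum_{j,l\in\II}C_{jl}\,Q(x_j,x_l)+\sum_{m=N}^{n-1}Q(\mu_m,\mu_m).
\end{equation}
The matrix $C$ depends on a small number $\delta>0$. For $1\le j\le N$ set
\[
 a_{\pm j}=\pm\bigl(1+\delta^{N+1-j}\bigr),\qquad
 b_{\pm j}=\pm\bigl(1+(N+2-j)\,\delta^{N+1-j}\bigr),
\]
and let
\begin{equation}\label{eq:C}
 C_{jl}=\frac{b_j-b_l}{a_j-a_l}\quad(j\ne l),\qquad C_{jj}=N+3-\max\{|j|,2\}.
\end{equation}

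\begin{maintheorem}\label{thm:metric}
Let $N\ge2$ and $n\ge4N^3$. For every sufficiently small $\delta>0$, formula \eqref{eq:metric} defines a metric of nonnegative sectional curvature on $M$. The torus $T^N$ of Hopf rotations acts freely and isometrically. The set $\ZZ(g)$ lies in a proper real algebraic subset of $M$; in particular it is nowhere dense and has measure zero.
\end{maintheorem}

Thus the rank of a free isometric torus action is unbounded in almost positive curvature. Dividing by subtori gives simply connected examples.

\begin{maintheorem}\label{thm:simply}
For $N\ge2$ and $n\ge4N^3$, the Hermitian symmetric space $(\CP^{2n-1})^N$ of rank $N$ admits almost positive curvature. For every $n\ge256$ there are infinitely many homotopy types of closed simply connected almost positively curved manifolds of dimension $16n-6$.
\end{maintheorem}

\subsection{Proof strategy and scope}
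A Cheeger deformation~\cite{Cheeger} of a product of two spheres by a nontransitive group leaves a flat plane at every point. Indeed, a vector normal to the orbits lies in a mixed plane, and that plane stays flat. We therefore need a larger supply of nonnegatively curved metrics on the acting group.

The middle term of \eqref{eq:metric} is a linear combination of the Hamiltonians and Casimir functions of the Gaudin model~\cite{Gaudin}. In Section~\ref{sec:gaudin} we compute its curvature with the splitting of rational functions used in the Adler--Kostant--Symes scheme~\cite{Adler,STS}. The curvature turns out to be a quadratic form in the commutator of two rational functions. It is known that Gaudin Hamiltonians degenerate, as the poles collide, to Hamiltonians indexed by a tree~\cite{AFV}, of the kind that generate the bending flows of Kapovich and Millson~\cite{KapovichMillson}. The limiting metric is an iterated Cheeger deformation, and comparison with it shows that our quadratic form is positive definite.

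The last term of \eqref{eq:metric} comes from a chain of subgroups. As in the work of Gao and Liu~\cite{GaoLiu}, such a chain makes the successive compressions of a flat plane commute. In Section~\ref{sec:flats} we use this to turn a flat plane at a generic point into a solution of an explicit system of matrix equations. The coefficients of the system are entries of a Gram matrix.

Section~\ref{sec:degeneration} is the main step. It shows that the system has no solution, even over $\C$, for generic coefficients. The passage to complex coefficients is what gives density: the set of coefficients admitting a complex solution is algebraic, so one point outside it is enough.

We do not obtain all finite groups, and we do not decide Rong's conjecture in positive curvature. The bound $4N^3$ is used only in Lemma~\ref{lem:compression} and has not been optimized.

\section{Preliminaries: cometrics and one-sided deformations}\label{sec:prelim}
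For covectors $\xi,\eta$ at a point of a Riemannian manifold, write
\[
 K(\xi,\eta)=\langle R(\xi^\sharp,\eta^\sharp)\eta^\sharp,\xi^\sharp\rangle
\]
for the unnormalized sectional curvature of their metric duals. If $\pi:E\to B$ is a Riemannian submersion, then the horizontal lift of $\xi^\sharp$ is $(\pi^*\xi)^\sharp$. O'Neill's formula~\cite{ONeill} therefore reads
\begin{equation}\label{eq:ONeill}
 K_B(\xi,\eta)=K_E(\pi^*\xi,\pi^*\eta)+\tfrac34\bigl|[X,Y]^{\mathrm{vert}}\bigr|^2,
\end{equation}
where $X,Y$ are horizontal fields extending the two lifts.

\subsection{Cheeger deformation by a left-invariant metric}
Let $G$ be a compact Lie group. We identify its Lie algebra $\gfr$ with $\gfr^*$ by an $\operatorname{Ad}$-invariant inner product $Q$. If $G$ acts on $M$, the \emph{momentum} of $\xi\in T_p^*M$ is the element $x\in\gfr$ with $Q(x,A)=\xi(A\cdot p)$ for all $A\in\gfr$.

\begin{lemma}\label{lem:Cheeger}
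Let $G$ act isometrically on $(M,g)$, and let $c$ be a left-invariant metric on $G$. Define $g'$ by $|\xi|_{g'}^2=|\xi|_g^2+|x|_c^2$, where $x$ is the momentum of $\xi$, regarded as a covector on $G$. If $\xi,\eta$ have momenta $x,y$, then
\[
 K_{g'}(\xi,\eta)\ge K_g(\xi,\eta)+K_c(x,y).
\]
\end{lemma}
\begin{proof}
The fibers of $M\times G\to M$, $(p,h)\mapsto h^{-1}p$, are the orbits of the diagonal left action, which is free and isometric. At $(p,e)$ the pullback of $\xi$ is $(\xi,-x)$. Hence $g'$ is the submersion metric, and \eqref{eq:ONeill} applies.
\end{proof}

\subsection{Curvature of a left-invariant metric}
Let a left-invariant metric on $G$ be given on covectors by $\langle x,y\rangle_C=Q(Cx,y)$, with $C$ symmetric and positive definite. Put $u=Cx$ and $v=Cy$. The standard curvature formula~\cite[Theorem 7.30]{Besse} becomes
\begin{equation}\label{eq:leftcurvature}
\begin{split}
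 K(x,y)={}&\tfrac14\bigl|[x,v]-[u,y]\bigr|_C^2-\bigl\langle[x,u],[y,v]\bigr\rangle_C\\
 &+\tfrac12Q\bigl([u,v],[x,v]+[u,y]\bigr)-\tfrac34\bigl|[u,v]\bigr|_{C^{-1}}^2.
\end{split}
\end{equation}
For scalar $C$ this is a positive multiple of $Q([x,y],[x,y])$.

\section{Gaudin metrics on products of compact groups}\label{sec:gaudin}
In this section $G=\UU(V)$. A positive definite real matrix $(C_{jl})_{j,l\in\II}$ defines a left-invariant metric on $G^{\II}$ with cometric $\sum C_{jl}Q(x_j,x_l)$. Suppose that
\[
 C_{jl}=\frac{b(a_j)-b(a_l)}{a_j-a_l}\quad(j\ne l),\qquad C_{jj}=b'(a_j),
\]
for distinct real numbers $a_j$ and a real polynomial $b$. By Hermite interpolation, \eqref{eq:C} has this form. We identify $x\in\gfr^{\II}$ with the rational function
\[
 x(\lambda)=\sum_{j\in\II}\frac{x_j}{\lambda-a_j}.
\]

\subsection{An exact curvature formula}
Every $\gfr$-valued rational function $f$ with finite poles only at the $a_j$ splits as $f_++f_-$, where $f_+$ is a polynomial and $f_-$ vanishes at infinity. Both classes of functions are closed under the bracket. Both are isotropic for the pairing
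\[
 (f,h)=\sum_{j\in\II}\Res_{\lambda=a_j}Q\bigl(f(\lambda),h(\lambda)\bigr).
\]

\begin{proposition}\label{prop:formula}
Put $F(\lambda)=[x(\lambda),y(\lambda)]$ and $L=2b\,(bF)_+-(b^2F)_+$. Then
\begin{equation}\label{eq:formula}
 K(x,y)=-(bF,L)-\tfrac34\sum_{j,l\in\II}(C^{-1})_{jl}\,Q\bigl(L(a_j),L(a_l)\bigr).
\end{equation}
\end{proposition}
\begin{proof}
Let $u=(bx)_+$ and $v=(by)_+$. Since
\[
 u(\lambda)=\sum_l\frac{b(\lambda)-b(a_l)}{\lambda-a_l}\,x_l,
\]
we have $u(a_j)=(Cx)_j$ and $\langle x,y\rangle_C=(bx,y)$. Put
\[
 \alpha=[x,v],\qquad\beta=[u,y],\qquad P=(bF)_+,\qquad w=\alpha_-+\beta_-.
\]
The functions $\alpha$, $\beta$, $[x,u]$ and $[y,v]$ have at most simple finite poles, and their residues are the corresponding brackets in \eqref{eq:leftcurvature}. Because $v-by$ and $u-bx$ vanish at infinity,
\[
 \alpha_+=\beta_+=P,\qquad [x,u]_+=[y,v]_+=0.
\]
The identity $[f_+,h_+]=([f_+,h]+[f,h_+]-[f,h])_+$, applied to $f=bx$ and $h=by$, gives
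\begin{equation}\label{eq:uv}
 [u,v]=\bigl(b(\alpha+\beta)-b^2F\bigr)_+=(bw)_++L.
\end{equation}
Substitute this in \eqref{eq:leftcurvature}, and denote the last sum in \eqref{eq:formula} by $|L|^2$. We obtain
\[
 K(x,y)=-(b\alpha_-,\beta_-)-(b[x,u],[y,v])-(L,w)-\tfrac34|L|^2.
\]
Now $(b\alpha_-,\beta_-)=(b\alpha,\beta)-(bP,w)$. The Jacobi identity gives, for each $\lambda$,
\[
 Q(\alpha,\beta)+Q([x,u],[y,v])=Q(F,[u,v]).
\]
Consequently
\[
 K(x,y)=-(bF,[u,v])+(bP-L,w)-\tfrac34|L|^2.
\]
Finally, isotropy yields
\[
 (bF,(bw)_+)=((bF)_-,bw)=((b^2F)_+-bP,w)=(bP-L,w).
\]
Together with \eqref{eq:uv}, this proves \eqref{eq:formula}.
\end{proof}

\subsection{Positivity near a tree}
For a quadratic form $q$ on a real vector space $W$, we also write $q$ for the form $q\otimes Q$ on $W\otimes\gfr$.

\begin{proposition}\label{prop:positive}
For sufficiently small $\delta>0$, the matrix \eqref{eq:C} is positive definite and the associated metric on $G^{\II}$ has nonnegative curvature. Moreover, $K(x,y)=0$ if and only if $[x(\lambda),y(\lambda)]\equiv0$.
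\end{proposition}
\begin{proof}
Let $W_\delta$ be the real span of the functions $(\lambda-a_j)^{-1}(\lambda-a_l)^{-1}$. Multiplication by $\prod_j(\lambda-a_j)^2$ identifies it with the polynomials of degree at most $4N-2$, so $\dim W_\delta=4N-1$. By \eqref{eq:formula}, there is a quadratic form $q_\delta$ on $W_\delta$ with $K(x,y)=q_\delta(F)$. We must show that $q_\delta$ is positive definite.

Let $\widetilde q_\delta$ be its pullback under the map $\Sym^2\R^{\II}\to W_\delta$ that sends $e_je_l$ to $(\lambda-a_j)^{-1}(\lambda-a_l)^{-1}$. Then
\begin{equation}\label{eq:S}
 K(x,y)=\widetilde q_\delta(S),\qquad S=\sum_{j,l}e_je_l\otimes[x_j,y_l].
\end{equation}

Consider the family $\TT$ consisting of $\II$, all singletons, and the sets $\{1,\ldots,m\}$ and $\{-1,\ldots,-m\}$ for $2\le m\le N$. It has $4N-1$ members. Each member $I$ that is not a singleton is the disjoint union of two members $I'$ and $I''$. From \eqref{eq:C},
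\[
 \lim_{\delta\to0}C=C_0:=\sum_{I\in\TT}\mathbf 1_I\mathbf 1_I^T.
\]
This matrix is positive definite, and hence so is $C$ for small $\delta$.

Give $G^{\TT}$ the bi-invariant product metric. Map it to $G^{\II}$ by $g_j=\prod_{I\ni j}h_I$, with the factors ordered by increasing $I$. The fibers are the orbits of the free isometric action generated by
\[
 (h_{I'},h_{I''},h_I)\longmapsto(h_{I'}k^{-1},h_{I''}k^{-1},kh_I),\qquad k\in G.
\]
Left translations in the singleton factors descend, so the submersion metric is left-invariant. At the identity, $x$ pulls back to $(x_I)_{I\in\TT}$, where $x_I=\sum_{j\in I}x_j$. Thus the cometric is given by $C_0$.

Put $z_I=[x_I,y_I]$. The first term of \eqref{eq:ONeill} is $\frac14\sum_I|z_I|^2$. For the second, let $Z$ be the vertical Killing field given by $I$ and $A\in\gfr$. Its dual one-form is a sum of left- and right-invariant forms. Hence $\langle[X,Y],Z\rangle=-dZ^\flat(X,Y)$ is the $Q$-product of $A$ with a signed sum of $z_I,z_{I'},z_{I''}$. At the identity, the Gram matrix of the vertical fields is a real positive definite matrix tensored with $Q$. The second term is therefore a real positive semidefinite quadratic form in the $z_I$.

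It follows that the curvature for $C_0$ has the form \eqref{eq:S}, with a quadratic form $\widetilde q_0\ge\frac14\sum_I\ell_I^2$. Here $\ell_I(e_je_l)$ equals $1$ if $j,l\in I$ and $0$ otherwise. The $\ell_I$ are linearly independent. Indeed, let $I$ be maximal among the sets occurring in a relation, and evaluate at $e_je_l$ with $j\in I'$ and $l\in I''$, or at $e_j^2$ if $I=\{j\}$. Thus $\widetilde q_0$ is positive definite on a subspace of dimension $4N-1$.

Take $x=s\otimes A$ and $y=t\otimes B$ in \eqref{eq:S}, with $s,t\in\R^{\II}$ and $[A,B]\ne0$. Since curvature is continuous in $C$, we get $\widetilde q_\delta(st)\to\widetilde q_0(st)$. The elements $s^2$, $t^2$ and $s^2-t^2$ are all products of this kind, and squares span $\Sym^2\R^{\II}$. Polarization gives $\widetilde q_\delta\to\widetilde q_0$. For small $\delta$, then, $\widetilde q_\delta$ is positive definite on a subspace of dimension $4N-1=\dim W_\delta$. So $q_\delta$ is positive definite.
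\end{proof}

Fix such a $\delta$ for the rest of the paper. From now on we use only that the $a_j$ are distinct and that $a_{-j}=-a_j$.

\begin{corollary}\label{cor:folded}
Extend $x\in\gfr^N$ to $\gfr^{\II}$ by $x_{-j}=\sigma(x_j)$. The left-invariant metric on $G^N$ with cometric $\sum_{j,l\in\II}C_{jl}Q(x_j,x_l)$ has nonnegative curvature, and $K(x,y)=0$ exactly when $[x(\lambda),y(\lambda)]\equiv0$.
\end{corollary}
\begin{proof}
Since $C_{-j,-l}=C_{jl}$, the automorphism $(g_j)\mapsto(\sigma(g_{-j}))$ of $G^{\II}$ is an isometry. Its fixed group is a totally geodesic copy of $G^N$. The fixed covectors are dual to its tangent vectors, and the induced metric is a constant multiple of the stated one.
\end{proof}

\section{Flat planes on the product of spheres}\label{sec:flats}
\subsection{Necessary conditions for flatness}
\begin{proposition}\label{prop:flat}
The metric \eqref{eq:metric} is $T^N$-invariant and has nonnegative curvature. Suppose that $K_g(\xi,\eta)=0$. Let $x_j,\mu$ and $y_j,\nu$ be the momenta \eqref{eq:momenta} of $\xi$ and $\eta$. Then:
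\begin{enumerate}
\item the components of $\xi$ and $\eta$ on each sphere are linearly dependent over $\R$;
\item $[x(\lambda),y(\lambda)]\equiv0$;
\item $[\mu_m,\nu_m]=0$ for $N\le m\le n$.
\end{enumerate}
\end{proposition}
\begin{proof}
The momentum of $\xi$ for the action of $G^N$ is $(x_1,\ldots,x_N)$. Apply Lemma~\ref{lem:Cheeger} to the round product and the metric of Corollary~\ref{cor:folded}. This produces the first two terms of \eqref{eq:metric}.

The resulting metric is invariant under the diagonal action of $\Sp(n)$, which commutes with $\sigma$. The momentum for the subgroup $\Sp(m)$ is $\frac12\mu_m$. Apply the lemma in turn to $\Sp(n-1),\ldots,\Sp(N)$, each with the bi-invariant cometric $4Q$. Every step preserves the invariance needed for the next. We arrive at \eqref{eq:metric}, and $K_g$ is bounded below by a sum of nonnegative terms. Their vanishing gives (i), (ii), and (iii) for $m<n$. The case $m=n$ is the coefficient of $\lambda^{-2}$ in (ii) at infinity.

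Hopf rotations preserve every $|v_j|$ and every $x_j$, so they are isometries.
\end{proof}

\subsection{Commuting compressions}
Let $e_1,\ldots,e_n$ be the quaternionic coordinate vectors, and let $\pi_m$ be the projection onto $\HH^m$. Call $p=(p_1,\ldots,p_N)$ \emph{regular} if every $N\times N$ submatrix of this quaternionic $n\times N$ matrix is invertible. The other points form a proper real algebraic subset of $M$.

\begin{lemma}\label{lem:compression}
Let $\Pi$ be a real two-plane of covectors at $p$ on which $K_g$ vanishes.
\begin{enumerate}
\item For each $m$ with $N<m\le n$, some nonzero element of $\Pi$ satisfies $\pi_{m-1}\mu e_m=0$.
\item If $p$ is regular and $n\ge4N^3$, some nonzero element of $\Pi$ satisfies $\mu_N=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
All linear algebra in this proof is quaternionic. Let $\mu,\nu$ belong to a basis of $\Pi$, and put $u=\pi_{m-1}\mu e_m$ and $w=\pi_{m-1}\nu e_m$. The upper left block of $[\mu_m,\nu_m]$ is $[\mu_{m-1},\nu_{m-1}]-uw^*+wu^*$. Hence $uw^*=wu^*$. If $u\ne0$, this forces $w=uq$ for a quaternion $q$, and then $q=\bar q$. This proves (i); compare the rank-one lemma in~\cite[Section 4]{GaoLiu}.

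Suppose that (ii) fails. For $N\le m\le n$, let $U_m$ be the sum of the images of the $\mu_m$ over all elements of $\Pi$. Proposition~\ref{prop:flat}(i) gives $1\le\dim U_m\le2N$. Also $U_{m'}\subset\pi_{m'}U_m$ for $m'\le m$. Put $r=2N(N-1)+1$, so that $N+2Nr\le n$. Among the $2N+1$ spaces $U_{N+ir}$, $0\le i\le2N$, two consecutive ones have equal dimension. Call them $U_{m-r}$ and $U_m$. Then $\pi_{m-r}$ is injective on $U_m$. By (i), each of the $r$ vectors $e_{m-r+1},\ldots,e_m$ therefore lies in $\ker\mu_m$ for some nonzero element of $\Pi$.

The operators $\mu_m$ commute. In a suitable orthonormal basis they are diagonal with entries $\mathbf i\phi_s$, where the $\phi_s$ are real linear forms on $\Pi$. At least one and at most $2N$ of these forms are nonzero. Choose a nonzero element of $\Pi$ in the kernel of each nonzero form. For any nonzero element of $\Pi$, the space $\ker\mu_m$ is contained in that of one of the chosen elements. So one chosen element has $\mu_m\ne0$ and annihilates at least $N$ coordinate vectors.

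Let $E$ be the span of $\pi_mp_1,\ldots,\pi_mp_N$. By \eqref{eq:momenta}, $\mu_m(E^\perp)\subset E$. If $\mu_m(E^\perp)=0$, then the image of $\mu_m$ lies in $E$. In either case the image contains a nonzero vector of $E$. This vector is orthogonal to $\ker\mu_m$, so $N$ of its coordinates vanish. That contradicts regularity.
\end{proof}

\subsection{The matrix equations}\label{subsec:matrix}
Put $\OO=\{\pm(N+1),\ldots,\pm n\}$, and let $\eps_j$ be the sign of $j$. We use complex matrices $X=(X_{kj})$ with rows indexed by $\II\cup\OO$ and columns indexed by $\II$. The rows in $\OO$ are called \emph{outer rows}. Define a complex-linear adjoint by
\[
 X^\dagger_{jk}=\eps_j\eps_kX_{-k,-j}\qquad(j\in\II,\ k\in\II\cup\OO).
\]
We call $X$ \emph{self-adjoint} if $X_{jk}=X^\dagger_{jk}$ for $j,k\in\II$. Let $\MM$ be the space of matrices with $X_{jj}+X_{-j,-j}=0$ for all $j\in\II$. A self-adjoint $X\in\MM$ satisfies
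\begin{equation}\label{eq:zerodiagonal}
 X_{jj}=X_{-j,j}=0.
\end{equation}

Let $\mathcal H$ be the vector space of all self-adjoint matrices $H$. These are the coefficients of our equations. For $H\in\mathcal H$ we have $H_{-j,j}=0$, and we write
\[
 t_{|j|}=H_{jj},\qqua\gamma_{lj}=\frac{H_{lj}}{a_j-a_l}\quad(l,j\in\II,\ l\ne j).
\]
For $j\in\II$ and $k\ne j$, define
\begin{equation}\label{eq:D}
 \DD(X)_{kj}=\sum_{l\in\II\setminus\{j\}}X_{kl}\gamma_{lj}-\frac{(X^\dagger H)_{kj}}{a_j-a_k},
\end{equation}
where the last term is omitted if $k\in\OO$. For $o\in\OO$, define a vector indexed by $k\in\II$ by
\begin{equation}\label{eq:R}
 \RR_o(X)_k=\sum_{j\in\II}(X_{kj}-X^\dagger_{kj})H^\dagger_{jo}-X^\dagger_{ko}.
\end{equation}

\begin{definition}\label{def:solution}
A \emph{solution for $H$} is a linearly independent pair $X,Y\in\MM$ such that $X$ is self-adjoint, the vectors $\RR_o(X)$ and $\RR_o(Y)$ are linearly dependent for every $o\in\OO$, and the following holds for $i=1,\ldots,N$.
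\begin{itemize}[leftmargin=3.2em]
\item[$(\mathrm F_i)$] The span of $X,Y$ contains a nonzero $W$ whose columns $\pm i$ vanish, such that for every $U$ in the span the two arrays
\[
 \bigl(\DD(W)_{kj}\bigr)_{j=\pm i,\ k\ne j}\qquad\text{and}\qquad\bigl(\eps_jU_{kj}\bigr)_{j=\pm i,\ k\ne j}
\]
are linearly dependent.
\end{itemize}
\end{definition}

Now let $p\in M$ be regular. Put $p_o=e_o$ for $N<o\le n$, and $p_{-k}=Jp_k$ for $1\le k\le n$. The vectors $p_k$, $k\in\II\cup\OO$, form a complex basis of $V$. Let $H(p)_{kj}=p_k^*p_j$, using the complex Hermitian product. Then $H(p)\in\mathcal H$. For $c\in(0,\infty)^N$, define $H(cp)$ in the same way from $c_1p_1,\ldots,c_Np_N$.

\begin{lemma}\label{lem:translation}
If $p\in\ZZ(g)$ is regular, then $H(cp)$ has a solution for every $c\in(0,\infty)^N$.
\end{lemma}
\begin{proof}
Replacing $(p_j,v_j)$ by $(c_jp_j,c_j^{-1}v_j)$ does not change the momenta. So we may suppress $c$, provided that we do not assume $|p_j|=1$.

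Given a covector, put $v_{-j}=Jv_j$ for $j>0$ and write $v_j=\sum_kp_kX_{kj}$. Then $x_j=v_jp_j^*-p_jv_j^*$ for all $j\in\II$, and $X^\dagger$ is the conjugate transpose of $X$. Adding a real multiple of $p_j$ to $v_j$ leaves $x_j$ unchanged, and there is a unique such adjustment with $X\in\MM$. This embeds $T_p^*M$ in a real form of $\MM$. In particular, independent covectors give matrices that are independent over $\C$.

Choose a basis $\xi,\eta$ of a flat plane with $\mu_N=0$ for $\xi$, as in Lemma~\ref{lem:compression}(ii). Let $X,Y$ be the corresponding matrices. The vectors $\pi_Np_k$, $k\in\II$, are independent, and
\[
 \mu_N=\sum_{k,j\in\II}(X_{kj}-X^\dagger_{kj})\,(\pi_Np_k)(\pi_Np_j)^*.
\]
Hence $X$ is self-adjoint. Similarly, $\pi_N\mu p_o=\sum_{k\in\II}\pi_Np_k\,\RR_o(X)_k$. Lemma~\ref{lem:compression}(i) shows that $\RR_o(X)$ and $\RR_o(Y)$ are dependent.

It remains to check $(\mathrm F_i)$. Put $x^{(j)}=\sum_{l\ne j}x_l/(a_j-a_l)$. For $k\ne j$, the number $\DD(X)_{kj}$ is the coefficient of $p_k$ in $x^{(j)}p_j$. By Proposition~\ref{prop:flat}(i), the plane contains a nonzero covector with zero $i$-th component. Let $W$ be its matrix and $w_j$ its momenta. Complete it to a basis of the plane by a covector with matrix $U$ and $i$-th momentum $A=up_i^*-p_iu^*$. The residue at $a_i$ in Proposition~\ref{prop:flat}(ii) gives
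\[
 [A,w^{(i)}]=0.
\]

If $u\in\C p_i$, the second array in $(\mathrm F_i)$ vanishes. Otherwise $A$ has rank two, with distinct eigenvalues on its image. On that image, $w^{(i)}$ is a real combination of $A$ and $\sqrt{-1}$ times the identity. Therefore $w^{(i)}p_i\equiv\theta u$ modulo $\C p_i$ for some $\theta\in\R$. Since $w^{(-i)}=-\sigma(w^{(i)})$, we also have $w^{(-i)}p_{-i}\equiv-\theta Ju$ modulo $\C p_{-i}$. Thus $\DD(W)_{kj}=\theta\eps_jU_{kj}$ for $j=\pm i$ and $k\ne j$.
\end{proof}

\section{Degeneration of the Gram matrix}\label{sec:degeneration}
\begin{theorem}\label{thm:algebra}
The matrices $H\in\mathcal H$ that have a solution form a proper complex algebraic subset of $\mathcal H$.
\end{theorem}

Definition~\ref{def:solution} consists of closed algebraic conditions on $H$, the plane spanned by $X,Y$, the line $\C X$, and the $N$ lines $\C W$. Projection along a projective variety is a closed map~\cite[Theorem 3.12]{Harris}, so the set in the theorem is algebraic. We have to find one $H$ outside it.

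\subsection{A choice of off-diagonal entries}
A subset $A\subset\II$ is called \emph{symmetric} if $A=-A$.

\begin{lemma}\label{lem:generic}
The entries $H_{lj}$ with $l,j\in\II$ and $l\ne j$ can be chosen to have the following properties.
\begin{enumerate}
\item If $A,B$ are disjoint and symmetric, every minor of $(\gamma_{jl})_{j\in A,\,l\in B}$ is nonzero.
\item If $\Lambda'\cap(-\Lambda')=\emptyset$ and $h\in\Lambda'$, the rows $l\ne h$ of $(\gamma_{l,-m})_{l,m\in\Lambda'}$ are independent.
\item Let $A,B$ be disjoint and symmetric, with $|B|>|A|$. Let $P(\lambda)$ be an $A\times A$ matrix polynomial of degree at most one with $P(\lambda)^\dagger=P(-\lambda)$. If $P(a_l)$ annihilates the vector $\gamma_l=(\gamma_{jl})_{j\in A}$ for every $l\in B$, then $P=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
These are finitely many Zariski open conditions, so it is enough to satisfy them separately. In (i) and (iii), the entries indexed by $A\times B$ are independent coordinates on $\mathcal H$. This proves (i).

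In (ii), the matrix $(\eps_m\gamma_{l,-m})$ is an arbitrary skew-symmetric matrix. If its size is even, it can be taken invertible. If its size is odd, the principal submatrix omitting $h$ can be taken invertible.

For (iii), choose an injection $\phi:A\to B$ with $\phi(-j)=-\phi(j)$, and an index $l_*\in B\setminus\phi(A)$. Let $\gamma_{\phi(j)}$ be the $j$-th coordinate vector, and let $\gamma_{l_*}=(1,\ldots,1)$. Then $P_{kj}$ vanishes at $a_{\phi(j)}$. Since $P_{kj}(\lambda)=\pm P_{-j,-k}(-\lambda)$, it also vanishes at $a_{\phi(k)}$. So $P$ is diagonal. Each $P_{jj}$ then vanishes at both $a_{\phi(j)}$ and $a_{l_*}$, and $P=0$.
\end{proof}

For the rest of the section these entries are fixed, and the outer rows of $H$ are zero. The diagonal entries $t_1,\ldots,t_N$ are positive variables. Column $j$ of $\DD(X)$ involves only $t_{|j|}$ among them.

\subsection{The limiting equations}
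For a matrix $Y$ with zero outer rows, put
\[
 \NN(Y)_{kj}=\frac{Y_{kj}-Y^\dagger_{kj}}{a_j-a_k}\qquad(k,j\in\II,\ k\ne j).
\]
When $t_i\to\infty$, condition $(\mathrm F_i)$ will be replaced by the following condition on a pair $X,Y$ with zero outer rows and $X$ self-adjoint.
\begin{itemize}[leftmargin=3.2em]
\item[$(\mathrm E_i)$] The columns $\pm i$ of $X$ vanish, and there is $(\kappa,\theta,\tau)\in\C^3\setminus\{0\}$ such that, for $j=\pm i$ and $k\in\II$,
\begin{align}
 \kappa\,\DD(X)_{kj}&=\theta\,\eps_jY_{kj}+\tau\,\NN(Y)_{kj}&&(k\ne j),\label{eq:E1}\\
 \tau\,Y_{kj}&=0&&(|k|\le i).\label{eq:E2}
\end{align}
\end{itemize}
This condition does not involve $t_1,\ldots,t_N$. Both $(\mathrm E_i)$ and $(\mathrm F_i)$ are preserved under limits of independent pairs to independent pairs, under rescaling $X$ or $Y$, and under replacing $Y$ by $Y+cX$.

We will use one identity twice. Suppose that $X$ is self-adjoint, $h,j\in\II$, $j\ne h$ and $X_{hj}=0$. Combining the two terms of \eqref{eq:D} gives
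\begin{equation}\label{eq:row}
 \DD(X)_{hj}=\frac1{a_j-a_h}\sum_{l\ne j}(a_l-a_h)X_{hl}\gamma_{lj}.
\end{equation}

\subsection{A vanishing row}
\begin{lemma}\label{lem:row}
There is no independent pair $X,Y\in\MM$ for which row $h$ of $X$ is nonzero, row $h$ of $Y$ is zero, and one of the following holds.
\begin{enumerate}
\item $h\in\OO$, and $(\mathrm F_i)$ holds for all $i$.
\item $h\in\II$, both matrices have zero outer rows, $X$ is self-adjoint, the columns $\pm h$ of $Y$ vanish, and $(\mathrm F_i)$ or $(\mathrm E_i)$ holds for each $i\ne|h|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that such a pair exists. We will show that $Y=0$. Row $h$ of $\DD(Y)$ vanishes, and in case (ii) so does row $h$ of $\NN(Y)$. Let
\[
 \Lambda=\{l\in\II:X_{hl}\ne0\},\qquad B=\Lambda\cup(-\Lambda).
\]
In case (ii), \eqref{eq:zerodiagonal} gives $\pm h\notin B$.

For $l\in\Lambda$, condition $(\mathrm F_{|l|})$ holds because column $l$ of $X$ is nonzero. The entry $(h,l)$ shows that its matrix $W$ is a multiple of $Y$. Since $\DD(Y)_{hl}=0$ and $X_{hl}\ne0$, we conclude that the columns of $Y$ in $B$ vanish and
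\begin{equation}\label{eq:B}
 \DD(Y)_{km}=0\qquad(m\in B,\ k\ne m).
\end{equation}

Call $j\in\II$ \emph{occupied} if the columns $\pm j$ of $Y$ are not both zero. Such an index is not in $B$ and is different from $\pm h$. Let $A$ be the symmetric set of occupied $j$ with $\DD(X)_{hj}=\DD(X)_{h,-j}=0$. By \eqref{eq:D} in case (i), and by \eqref{eq:row} in case (ii), the rows of $(\gamma_{lj})_{l\in\Lambda,\,j\in A}$ are dependent. Lemma~\ref{lem:generic}(i) gives $|\Lambda|>|A|$, and hence
\begin{equation}\label{eq:size}
 |B|\ge|A|+1.
\end{equation}

Every occupied $j\notin A$ is of one of two types:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the columns $\pm j$ of $Y$ have no nonzero off-diagonal entry;
\item $(\mathrm E_{|j|})$ holds with $\kappa=0$ and $\tau\ne0$.
\end{enumerate}
To see this, suppose that (a) fails. If $(\mathrm F_{|j|})$ holds, we may take $W=X-cY$, and the columns $\pm j$ of $\DD(W)$ are multiples of those of $Y$ off the diagonal. Row $h$ then gives $j\in A$. If $(\mathrm E_{|j|})$ holds with $\kappa\ne0$, row $h$ of \eqref{eq:E1} again gives $j\in A$. Finally, $\kappa=\tau=0$ would imply (a).

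\smallskip\noindent\emph{Indices of type \textup{(b)}.}
Suppose that there is an occupied index $j\notin A$ of type (b), and take one with $|j|$ minimal. Choose its sign so that column $-j$ of $Y$ is nonzero. Then the vector $c_l=Y^\dagger_{jl}$ is nonzero. By \eqref{eq:E2}, $c_{\pm j}=Y_{j,\pm j}=0$. Equation \eqref{eq:E1} for the entry $(-l,-j)$ reads
\begin{equation}\label{eq:typeb}
 Y_{jl}=\bigl(1-\vartheta(a_l-a_j)\bigr)c_l
\end{equation}
for a constant $\vartheta$.

Row $j$ of $Y$ is supported in $A$. Indeed, columns of type (a) contribute nothing to it, and neither do columns of type (b) outside $A$, by minimality and \eqref{eq:E2}. Thus $c$ is supported in $A\cup\{l_0\}$, where $l_0$ is the index, if there is one, at which the factor in \eqref{eq:typeb} vanishes. Substituting \eqref{eq:typeb} in \eqref{eq:B} with $k=j$, and multiplying by $a_m-a_j$, we obtain
\begin{equation}\label{eq:typebrow}
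 \bigl(1-\vartheta(a_m-a_j)\bigr)\sum_{l\ne m}(a_l-a_j)c_l\gamma_{lm}=t_{|m|}c_m\qquad(m\in B).
\end{equation}

If $l_0\in B$, the equation with $m=l_0$ gives $c_{l_0}=0$. The other $|B|-1\ge|A|$ equations then give $c=0$ by Lemma~\ref{lem:generic}(i). Otherwise the support of $c$ is disjoint from $B$ and has at most $|A|+1\le|B|$ elements, and the same lemma gives $c=0$. This contradiction excludes type (b).

\smallskip\noindent\emph{Indices of type \textup{(a)}.}
Let $j\notin A$ be occupied of type (a), so that $Y_{jj}\ne0$. The only nonzero entry in row $j$ of $Y^\dagger$ is $Y^\dagger_{jj}=-Y_{jj}$. Hence \eqref{eq:B} says that
\[
 2Y_{jj}\gamma_{jm}+\sum_{l\in A}Y_{jl}\gamma_{lm}=0\qquad(m\in B).
\]
This contradicts \eqref{eq:size} and Lemma~\ref{lem:generic}(i).

\smallskip\noindent\emph{The remaining block.}
All nonzero columns of $Y$ now lie in $A$. For a row $k\notin A$, outer or not, \eqref{eq:B} reduces to $\sum_{l\in A}Y_{kl}\gamma_{lm}=0$ for $m\in B\setminus\{k\}$. There are at least $|A|$ such equations, so the row is zero. Thus $Y$ is an $A\times A$ matrix. Put
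\[
 P(\lambda)=(\lambda-\mathsf a)Y-Y^\dagger(\lambda-\mathsf a),\qquad\mathsf a=\diag(a_l)_{l\in A}.
\]
The operation $\dagger$ reverses products and $\mathsf a^\dagger=-\mathsf a$, so $P(\lambda)^\dagger=P(-\lambda)$. For $k\in A$ and $m\in B$,
\[
 \bigl(P(a_m)\gamma_m\bigr)_k=(a_m-a_k)\,\DD(Y)_{km}=0.
\]
Lemma~\ref{lem:generic}(iii) gives $P=0$. Therefore $Y$ is self-adjoint and commutes with $\mathsf a$, so it is diagonal. By \eqref{eq:zerodiagonal}, $Y=0$.
\end{proof}

\subsection{Removing one sphere}
For $1\le s\le N+1$, an \emph{$s$-solution} is an independent pair $X,Y\in\MM$ with zero outer rows and $X$ self-adjoint that satisfies $(\mathrm E_i)$ for $i<s$ and $(\mathrm F_i)$ for $i\ge s$.

\begin{proposition}\label{prop:step}
Let $s\le N$. If an $s$-solution exists for all positive $t_1,\ldots,t_N$, then so does an $(s+1)$-solution.
\end{proposition}
\begin{proof}
Fix $t_i$ for $i\ne s$, and take $s$-solutions along a sequence $t=t_s\to\infty$. We may assume that $X,Y$ are orthonormal for a fixed Hermitian product on $\MM$. After passing to a subsequence, they converge to an independent pair $X',Y'$. This pair satisfies all the conditions with $i\ne s$, none of which involves $t$. We claim that it satisfies $(\mathrm E_s)$.

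Suppose first that the columns $\pm s$ of $X$ vanish along a subsequence. Then $(\mathrm F_s)$ implies $(\mathrm E_s)$ with $\tau=0$, and this passes to the limit.

We may therefore assume that these columns are never both zero. By \eqref{eq:zerodiagonal}, they contain a nonzero off-diagonal entry. So $(\mathrm F_s)$ provides $\beta,\theta\in\C$, depending on $t$, such that
\begin{equation}\label{eq:Fs}
 Y_{kj}=\beta X_{kj}\quad\text{for all }k,\qquad \DD(Y-\beta X)_{kj}=\theta\eps_jX_{kj}\quad(k\ne j).
\end{equation}
Here and in the next two displays, $j=\pm s$. Let $\DD^0$ denote $\DD$ with $t=0$. Since $(Y-\beta X)^\dagger_{kj}=Y^\dagger_{kj}-Y_{kj}$, the second equation is
\begin{equation}\label{eq:split}
 \DD^0(Y)_{kj}-\beta\,\DD^0(X)_{kj}+t\,\NN(Y)_{kj}=\theta\eps_jX_{kj}.
\end{equation}

\smallskip\noindent\emph{Case 1: the columns $\pm s$ of $X'$ vanish.}
If those of $Y'$ also vanish, $(\mathrm E_s)$ holds with coefficients $(0,1,0)$. Otherwise $\beta\to\infty$, and we rewrite \eqref{eq:split} as
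\[
 \DD^0(X)_{kj}-\beta^{-1}\DD^0(Y)_{kj}=-\frac{\theta}{\beta^2}\,\eps_jY_{kj}+\frac t\beta\,\NN(Y)_{kj}.
\]
Normalize $(1,-\theta/\beta^2,t/\beta)$ to unit length and pass to a convergent subsequence. Because $\DD^0(X')$ and $\DD(X')$ agree in the columns $\pm s$, the limit is \eqref{eq:E1}.

The rows $k$ of $X$ with $|k|<s$ vanish by self-adjointness. With \eqref{eq:zerodiagonal} and \eqref{eq:Fs}, this gives $Y_{k,\pm s}=0$ for $|k|\le s$. So \eqref{eq:E2} holds in the limit, and $(\mathrm E_s)$ follows.

\smallskip\noindent\emph{Case 2: the columns $\pm s$ of $X'$ are not both zero.}
We show that this case does not occur. Here $\beta$ converges. Replacing $Y$ by $Y-\beta X$, we may assume that $\beta=0$, and the limiting pair is still independent. Choose $h=\pm s$ so that row $h$ of $X'$ is nonzero.

In the entry $(h,-h)$ of \eqref{eq:split}, both $\NN(Y)$ and $X$ vanish. That entry therefore passes to the limit:
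\begin{equation}\label{eq:extra}
 \DD^0(Y')_{h,-h}=0.
\end{equation}
Next divide \eqref{eq:split} by $t$. The ratio $\theta/t$ converges, say to $\vartheta$, and
\[
 -(Y')^\dagger_{kj}=\vartheta\eps_j(a_j-a_k)X'_{kj}\qquad(j=\pm s).
\]
Taking $j=-h$ and $k=-l$, we find a constant $c$ such that
\begin{equation}\label{eq:slope}
 Y'_{hl}=c\,(a_l-a_h)X'_{hl}\qquad(l\in\II).
\end{equation}
Lemma~\ref{lem:row}(ii) shows that $c\ne0$.

Let $\Lambda$ be the support of row $h$ of $X'$. For $l\in\Lambda$ we have $|l|>s$, so $(\mathrm F_{|l|})$ holds. By \eqref{eq:slope}, its matrix $W$ is a multiple of $Y'-c(a_l-a_h)X'$. Since $a_{-l}\ne a_l$, it follows that $-l\notin\Lambda$. For $j\notin\Lambda\cup\{h\}$, set
\[
 \Sigma_j=\sum_{l\in\Lambda}(a_l-a_h)X'_{hl}\gamma_{lj}.
\]
Row $h$ of $(Y')^\dagger$ is zero. Hence \eqref{eq:slope} and \eqref{eq:row} give
\[
 \DD(Y')_{hj}=c\,\Sigma_j,\qquad \DD(X')_{hj}=\frac{\Sigma_j}{a_j-a_h},
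\]
for any value of $t$. For $m\in\Lambda$, the entry $(h,-m)$ in $(\mathrm F_{|m|})$ now reads
\[
 c\,\Bigl(1-\frac{a_m-a_h}{a_{-m}-a_h}\Bigr)\Sigma_{-m}=0.
\]
Thus $\Sigma_{-m}=0$. Also $\Sigma_{-h}=0$ by \eqref{eq:extra}. These equations give a nontrivial relation among the rows in Lemma~\ref{lem:generic}(ii) for $\Lambda'=\Lambda\cup\{h\}$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Suppose that every $H\in\mathcal H$ has a solution. Consider the matrices fixed after Lemma~\ref{lem:generic}. Their outer rows vanish, so $\RR_o(X)_k=-X^\dagger_{ko}$. For a solution $X,Y$, each outer row of $X$ is therefore linearly dependent on the same row of $Y$, or the latter is zero.

If some outer row $h$ were nonzero in either matrix, the span would have a basis whose first element has nonzero row $h$ and whose second has zero row $h$. The conditions $(\mathrm F_i)$ depend only on the span, so this contradicts Lemma~\ref{lem:row}(i). Hence $X,Y$ is a $1$-solution.

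By Proposition~\ref{prop:step}, there is an $(N+1)$-solution. All columns of its first matrix vanish, contrary to independence.
\end{proof}

\section{Almost positivity and the topology of the quotients}\label{sec:topology}
\subsection{The zero locus}
\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Nonnegativity and invariance were proved in Proposition~\ref{prop:flat}, and the Hopf action is free. By Theorem~\ref{thm:algebra}, a nonzero polynomial $f$ on $\mathcal H$ vanishes at every matrix having a solution.

The matrices $H(cp)$ lie in the real form of $\mathcal H$ on which $\dagger$ is the conjugate transpose. A point of this real form amounts to a quaternionic Hermitian $N\times N$ matrix $S$ and a quaternionic $(n-N)\times N$ matrix $Z$. For $H(cp)$, these are the Gram matrix of the vectors $c_jp_j$ and their last $n-N$ coordinates. Every pair for which $S-Z^*Z$ is positive definite occurs in this way. Such pairs form a nonempty open subset of the real form, so $f$ cannot vanish on all of them.

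Choose $c$ so that the polynomial function $p\mapsto f(H(cp))$ is not identically zero on $M$. By Lemma~\ref{lem:translation}, every point of $\ZZ(g)$ is either a zero of this function or not regular. Both sets are proper real algebraic subsets of the connected analytic manifold $M$. Their union is nowhere dense and has measure zero.
\end{proof}

\begin{corollary}\label{cor:quotients}
For every closed subgroup $\Gamma\subset T^N$, the quotient metric on $M/\Gamma$ is almost positively curved.
\end{corollary}
\begin{proof}
By \eqref{eq:ONeill}, the quotient has nonnegative curvature. It has positive curvature on the image of $M\setminus\ZZ(g)$, which is open and dense.
\end{proof}

\subsection{Fundamental groups and simply connected quotients}
\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Apply Corollary~\ref{cor:quotients} to $\Gamma=\Z_{q_1}\times\cdots\times\Z_{q_N}$. The manifold $M$ is simply connected, so $\pi_1(M/\Gamma)=\Gamma$. The action preserves orientation because it extends to the connected group $T^N$. The metric \eqref{eq:metric} is real-analytic. Every finite abelian group with at most $N$ generators is such a product of cyclic groups.
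\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simply}]
The first assertion is the case $\Gamma=T^N$ of Corollary~\ref{cor:quotients}. For the second, take $N=4$ and $k\ge1$. Let $M_k$ be the quotient of $M$ by the subtorus
\[
 \{(z,z,w,zw^k):z,w\in S^1\}\subset T^4.
\]
It is simply connected and has dimension $16n-6$.

In the fibration $M\to M_k\to BT^2$, the fiber is $(4n-2)$-connected and $H^{4n}(M;\Z)=0$. Write $H^*(BT^2;\Z)=\Z[x,y]$. The four generators of $H^{4n-1}(M;\Z)$ transgress to the Euler classes $x^{2n}$, $x^{2n}$, $y^{2n}$ and $(x+ky)^{2n}$. Thus $H^{4n}(M_k;\Z)$ is the group of homogeneous polynomials of degree $2n$ modulo these classes. Its torsion subgroup has order
\[
 \gcd\Bigl\{\binom{2n}{i}k^i:0<i<2n\Bigr\},
\]
a positive multiple of $k$. These orders are unbounded, so infinitely many homotopy types occur.
\end{proof}

\section{Further questions}\label{sec:questions}
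It remains to decide whether every finite group is the fundamental group of an almost positively curved manifold. Every finite group acts freely on a product of spheres, through the actions coinduced from its cyclic subgroups. Those actions permute the factors. Our metric assigns a different pole $a_j$ to each factor, so the construction does not make the permutations isometric.

We also do not know whether an odd-dimensional manifold in Theorem~\ref{thm:groups} admits positive curvature. An affirmative answer for $(L_p^{4n-1})^3$, with $n$ fixed and infinitely many primes $p$, would disprove Rong's conjecture. By Berger's theorem, such metrics could not keep the torus symmetry used here.

\end{document}
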